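# The slow manifold of the Boussinesq equations: sharp exponential accuracy, non-existence, and optimal balance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional inviscid rotating stratified Boussinesq equations at small Rossby number $\varepsilon$. We construct a slow manifold that is invariant up to $O(e^{-c/\varepsilon})$ for data of any size in $H^3$, with no spatial analyticity. We prove that no Lipschitz graph containing the steady geostrophic flows is invariant to better than $e^{-C/\varepsilon}$. In particular, none is exactly invariant. We then justify the method of optimal balance for these equations. Its boundary value problem is well posed, and backward–forward nudging converges at rate $O(\varepsilon)$ per sweep. Its error is $O(\exp(-c\varepsilon^{-1/\sigma}))$ if and only if the ramp is of Gevrey class $\sigma$.

## 1. Introduction

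### 1.1 Setting

Fix $f,N>0$. On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ consider
$$
\begin{aligned}
&\partial_tv+v\cdot\nabla v+\varepsilon^{-1}(fe_3\times v-Nbe_3)+\nabla p=0,\qquad \operatorname{div}v=0,\\
&\partial_tb+v\cdot\nabla b+\varepsilon^{-1}Nv_3=0 .
\end{aligned}\tag{1}
$$
Let $\mathcal H^s$ be the space of real, mean-zero $u=(v,b)\in H^s$ with $\operatorname{div}v=0$, and let $\Pi$ be the orthogonal projection onto it. We write $\|\cdot\|_r$ for the $H^r$ norm. Throughout, $s\ge3$ is an integer, and solutions are continuous in time with values in $\mathcal H^s$.

Put $\mathcal Ju=(fe_3\times v-Nbe_3,\,Nv_3)$ and $L=\Pi\mathcal J\Pi$. Then (1) is the case $\rho\equiv1$ of
$$
\partial_tu+\varepsilon^{-1}Lu+\rho(t)\,\Pi(v\cdot\nabla u)=0.\tag{2}
$$
The kernel of $L$ in $\mathcal H^s$ consists of the geostrophic fields
$$
G\psi=(-\partial_2\psi,\ \partial_1\psi,\ 0,\ \beta\partial_3\psi),\qquad \beta=f/N .
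$$
Let $P$ be the orthogonal projection onto them. Then $Q=\Pi-P$ projects onto the inertia–gravity waves. A *slow manifold* is a graph $Qu=h(Pu)$ that is invariant, or nearly invariant, under (1).

*Optimal balance* [21, 13, 16] is a numerical method for computing points of such a graph. A *ramp* is a nondecreasing $\rho\in C^1(\mathbb R)$ with $\rho=0$ for $t\le0$ and $\rho=1$ for $t\ge T$. Given $a\in P\mathcal H^s$, one solves (2) on $[0,T]$ with
$$
Qu(0)=0,\qquad Pu(T)=a,\tag{3}
$$
and returns $\mathcal O(a)=Qu(T)$. In practice (3) is solved by iterating the *nudging map* $\Phi_a$. To compute $\Phi_a(w)$, solve (2) backward from $u(T)=a+w$, apply $P$ at time $0$, solve forward, and apply $Q$ at time $T$.

### 1.2 Previous results

*Upper bounds.* Bourgeois and Beale [2] justified quasi-geostrophic balance with error $O(\varepsilon)$. Temam and Wirosoetisno [18, 19], following Matthies [14], obtained the error $\exp(-c\varepsilon^{-1/4})$ for the viscous primitive equations. They need spatially analytic solutions in order to discard high Fourier modes, and they leave sharpness open. This is the strongest result I know for a three-dimensional geophysical flow model.

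*Lower bounds.* Lorenz and Krishnamurthy [10] argued that a five-mode model has no exact slow manifold. Vanneste and Yavneh [20] used exponential asymptotics to find waves of amplitude $\varepsilon^{-1/2}e^{-c/\varepsilon}$ generated by plane-wave disturbances of an unbounded Couette flow. Rosenau, Chouksey and Eden [16, §2.2] note that non-existence of an invariant slow manifold in realistic models is generally accepted, "but a proof is missing".

*Optimal balance.* To my knowledge, the rigorous theory is confined to a finite-dimensional model. Gottwald, Mohamad and Oliver [5] assumed that the boundary value problem is solvable, and proved the error bound $\exp(-c\varepsilon^{-1/3})$ for Gevrey-2 ramps. They left open the sharp exponent, Gevrey classes below 2, well-posedness, convergence of nudging, and the case of fluid equations. For the same model and short ramp times, Masur, Mohamad and Oliver [12] proved that nudging converges up to a residual of that size.

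### 1.3 New results

**Theorem 1 (exponential balance in Sobolev spaces).** Let $s\ge3$ and $M>0$. There are $c,C>0$ and, for small $\varepsilon$, polynomial maps $h^\varepsilon:P\mathcal H^s\to Q\mathcal H^s$ with the following properties.

(a) On the ball $\|a\|_s\le M$, both $\|h^\varepsilon\|_s$ and the $H^s$-Lipschitz constant of $h^\varepsilon$ are at most $C\varepsilon$. If $a\in P\mathcal H^s$ is a steady solution of (1), then $h^\varepsilon(a)=0$.

(b) If $u$ solves (1) and $\|u\|_s\le M$ between times $0$ and $t$, then $z=Qu-h^\varepsilon(Pu)$ satisfies
$$
\|z(t)\|_s\le e^{C|t|}\big(\|z(0)\|_s+Ce^{-c/\varepsilon}\big).
$$

(c) Let $R,T>0$ be arbitrary. If $M\ge M(R,T)$ and $\varepsilon$ is small, then for all $\|a\|_s\le R$ the solution with $u(0)=a+h^\varepsilon(a)$ exists and satisfies $\|u\|_s\le M$ for $|t|\le T$.

The field $G(\sin x_1\sin x_2)$ is a steady two-dimensional Euler flow in the kernel of $L$. Its multiples are therefore steady solutions of (1) for every $\varepsilon$.

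**Theorem 2 (the rate is sharp).** Let $s\ge3$ and $1\le r\le s$ be integers, and let $\gamma,\kappa,\tau>0$. Let $\mathcal B$ be an open ball in $P\mathcal H^s$ centred at $\bar u=\gamma G(\sin x_1\sin x_2)$. There are $C,\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Let $h:\mathcal B\to Q\mathcal H^s$ be any map with
$$
\|h(a)\|_s\le\kappa\|a-\bar u\|_s,\qquad \|h(a)-h(a')\|_r\le\kappa\|a-a'\|_r .\tag{4}
$$
Then there are a solution $u$ of (1) starting on the graph of $h$ and a time $t\in[0,\tau]$ such that $Pu([0,t])\subset\mathcal B$ and
$$
\|Qu(t)-h(Pu(t))\|_r\ge e^{-C/\varepsilon}.
$$

For $r=s$, condition (4) says that $h$ is $\kappa$-Lipschitz and $h(\bar u)=0$. The maps $h^\varepsilon$ satisfy it, so the two theorems match up to the constant in the exponent.

**Corollary (non-existence).** Fix any $\varepsilon>0$ and $s\ge3$. No Lipschitz graph over a neighbourhood $\mathcal V$ of $0$ in $P\mathcal H^s$ both contains the steady flows $\gamma G(\sin x_1\sin x_2)$ for all small $\gamma>0$ and is invariant under (1) for as long as $Pu$ stays in $\mathcal V$.

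The condition on steady flows is automatic if $h$ commutes with vertical translations and with the reflection $(x_3,v_3,b)\mapsto-(x_3,v_3,b)$. Indeed, an $x_3$-independent wave field has the form $(0,0,v_3,b)$, and the reflection reverses its sign.

A ramp is of *Gevrey class* $\sigma\ge1$ if $|\rho^{(j)}|\le C^j\,j!^{\,\sigma}$ for some $C$ and all $j\ge1$.

**Theorem 3 (optimal balance).** Let $s\ge4$ and $R,T>0$. There are $\delta,\varepsilon_0,C>0$ such that (a) and (b) hold for all $\varepsilon\le\varepsilon_0$, all ramps, and all $a,a'\in P\mathcal H^s$ of norm at most $R$.

(a) Problem (2)–(3) has exactly one solution with $\|Qu(T)\|_s\le\delta$. Moreover $\|\mathcal O(a)\|_s\le C\varepsilon$ and $\|\mathcal O(a)-\mathcal O(a')\|_1\le C\|a-a'\|_1$.

(b) If $w\in Q\mathcal H^s$ and $\|w\|_s\le\delta$, then $\|\Phi_a^j(w)-\mathcal O(a)\|_1\le(C\varepsilon)^j$ for all $j\ge1$.

Take $h^\varepsilon$ from Theorem 1 with any $M\ge R$, and put
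$$
\mathcal E(\varepsilon)=\sup_{\|a\|_s\le R}\|\mathcal O(a)-h^\varepsilon(a)\|_s .
$$

(c) For a fixed ramp and $\sigma\ge1$, we have $\mathcal E(\varepsilon)=O(\exp(-c\varepsilon^{-1/\sigma}))$ for some $c>0$ if and only if the ramp is of Gevrey class $\sigma$.

(d) There are explicit $\varepsilon$-dependent ramps for which $\mathcal E(\varepsilon)=O\big(\exp(-\frac{c}{\varepsilon\log(1/\varepsilon)})\big)$.

Ramps exist in every class $\sigma>1$, and no ramp is analytic. So fixed ramps attain every exponent below 1, but not 1, as the numerics of [5] suggested.

The ramp used in practice, $e^{-T/t}/(e^{-T/t}+e^{-T/(T-t)})$, has exponent exactly $1/2$. It is of class 2 by [5, Appendix B]. It is of no smaller class, because by Taylor's theorem a ramp of class $\sigma>1$ is $O(\exp(-ct^{-1/(\sigma-1)}))$ as $t\downarrow0$.

I do not treat boundaries or the hydrostatic and shallow water systems. I also do not know whether the logarithm in (d) is necessary.

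### 1.4 Method

The slaving iteration [22, 11] appears to lose a derivative at each step. We run it in Lagrangian variables, where it loses none. This rests on the observation of Ebin and Marsden [3] that the Euler equations are an ODE in $H^s$, which is in fact analytic [17, 7]. Neishtadt's shrinking-domain argument [15] then applies. The error is estimated in Eulerian variables, where $L$ is skew in every $H^r$.

For Theorem 2 we send a short wave packet, as in [4, 9], through a hyperbolic stagnation point. It emits an exponentially small wave, as in [20]. The strain then amplifies this wave relative to the potential vorticity until the Lipschitz bound fails.

## 2. Preliminaries

**The linear operator.** The operators $\Pi,P,Q,L$ are Fourier multipliers that vanish at $k=0$. Put
$$
\ell u=\partial_1v_2-\partial_2v_1+\beta\partial_3b,\qquad \Delta_*=\ell G=\partial_1^2+\partial_2^2+\beta^2\partial_3^2 .
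$$
Then $P=G\Delta_*^{-1}\ell$ and $\ell Q=0$, and $\|Pu\|_r$ is equivalent to $\|\ell u\|_{r-1}$.

For $k\ne0$, the matrix $L(k)$ is real and skew. On the three-dimensional range of $\Pi(k)$ its eigenvalues are $0$ and $\pm i\Omega(k)$, where
$$
\Omega(k)^2=-\tfrac12\operatorname{tr}L(k)^2=\frac{N^2(k_1^2+k_2^2)+f^2k_3^2}{|k|^2}.
$$
Hence $K=-N^{-2}\Delta_*^{-1}\Delta L$ is bounded on every $H^r$ and satisfies $KL=LK=Q$ and $QK=KQ=K$.

**Energy estimate.** Let $v\in H^s$ be divergence free, $0\le\rho\le1$, $0\le r\le s$, and $\mathsf M\in\{\Pi,Q\}$. Suppose $y=\mathsf My$ solves
$$
\partial_ty+\varepsilon^{-1}Ly+\rho\,\mathsf M(v\cdot\nabla y)=\mathcal R .
$$
Since $L$ is skew in $H^r$, the standard commutator estimate gives, in integrated form,
$$
\Big|\frac d{dt}\|y\|_r\Big|\le C\|v\|_s\|y\|_r+\|\mathcal R\|_r ,\tag{5}
$$
with $C$ independent of $\varepsilon$. The same estimate holds for scalar transport equations.

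As for the Euler equations [8], (2) is locally well posed in $\mathcal H^s$ in both time directions. Solutions depend continuously on their data, persist while $\|u\|_s$ is bounded, and are smooth in $x$ if their data are.

**Potential vorticity.** Let $\omega=\operatorname{curl}v$ and $D_t=\partial_t+\rho\,v\cdot\nabla$. From (2),
$$
\begin{aligned}
D_t\omega&=\rho\,\omega\cdot\nabla v+\varepsilon^{-1}(f\partial_3v+N\nabla b\times e_3),\\
D_t\partial_ib&=-\rho\,\partial_iv\cdot\nabla b-\varepsilon^{-1}N\partial_iv_3 .
\end{aligned}
$$
Put $\mathcal N(u)=N^{-1}\omega\cdot\nabla b$, which has mean zero. The two equations give
$$
D_t\ell u=\rho\,(\omega\cdot\nabla v_3-\beta\,\partial_3v\cdot\nabla b)=-\varepsilon\rho\,D_t\mathcal N(u).
$$
Therefore
$$
q(u):=\ell u+\varepsilon\rho\,\mathcal N(u)\quad\text{satisfies}\quad D_tq=\varepsilon\dot\rho\,\mathcal N(u).\tag{6}
$$
For $1\le r\le s$, the Sobolev product estimate gives
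$$
\|\mathcal N(u_1)-\mathcal N(u_2)\|_{r-1}\le C(\|u_1\|_s+\|u_2\|_s)\|u_1-u_2\|_r.\tag{7}
$$

## 3. Slaving without loss of derivatives

For a small real vector field $Y\in H^s$, the map $X=\mathrm{id}+Y$ is a diffeomorphism. Composition with $X^{\pm1}$ is bounded on $H^r$ for $0\le r\le s$ [3, 7]. For an operator $\mathsf M$, define its conjugate by
$$
\mathsf M_YU=\big(\mathsf M(U\circ X^{-1})\big)\circ X .
$$

**Lemma 1.** There is $r_0\in(0,1]$ such that, for $\mathsf M\in\{P,Q,K\}$, the map $Y\mapsto\mathsf M_Y$ extends to a bounded holomorphic map from the complex ball $\|Y\|_s<2r_0$ into the bounded operators on $H^s(\mathbb T^3;\mathbb C^4)$.

*Proof.* Let $\mathrm{av}$ denote the mean value. The entries of $\mathsf M$ are polynomials in the operators $(\Delta+\mathrm{av})^{-1}\partial_i\partial_j$ and $(\Delta_*+\mathrm{av})^{-1}\partial_i\partial_j$. Conjugation respects sums, products and inverses.

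The conjugate of $\partial_i$ is $\sum_j[(I+DY)^{-1}]_{ji}\partial_j$. The conjugate of $\mathrm{av}$ is $U\mapsto\mathrm{av}(U\det(I+DY))$. Now $H^{s-1}$ is a Banach algebra that acts on $H^{s-2}$ by multiplication. So the conjugates of $\partial_i\partial_j$, $\Delta+\mathrm{av}$ and $\Delta_*+\mathrm{av}$ are holomorphic near $Y=0$ as operators $H^s\to H^{s-2}$. The last two are invertible at $Y=0$, and a Neumann series inverts them holomorphically nearby. ∎

Let $Z=(Y,A)$, where $\|Y\|_s<r_0$ and $A\in H^s(\mathbb T^3;\mathbb C^4)$. For $W\in H^s(\mathbb T^3;\mathbb C^4)$, put $U=A+W$ and let $V$ denote the first three components of $U$. Define
$$
\mathcal S(Z,W)=\big(V,\ (DP_Y[V])U\big),\qquad \mathcal F(Z,W)=(DQ_Y[V])U ,
$$
where $DP_Y[V]$ is the derivative of $Y\mapsto P_Y$ in the direction $V$. By Lemma 1 these maps are holomorphic from $H^s$ to $H^s$. They are bounded, and Lipschitz in $W$, when $A$ and $W$ range over bounded sets.

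Set $H_0=0$ and
$$
H_{j+1}(t,Z)=\varepsilon K_Y\Big[\rho\,\mathcal F(Z,H_j)-\partial_tH_j-\rho\,DH_j\,\mathcal S(Z,H_j)\Big],\tag{8}
$$
where $DH_j$ is the derivative in $Z$. Each $H_j$ is holomorphic in $Z$ and real for real $Z$. It is a polynomial in $A$ and in $\rho(t),\dots,\rho^{(j-1)}(t)$.

Put $h_j(t,a)=H_j(t,0,a)$, which takes values in the range of $Q$. Write $g_j(a)$ for the time-independent map obtained when $\rho\equiv1$. For a ramp of class $C^n$, the derivatives of $\rho$ up to order $n$ vanish at $0$ and $T$, so
$$
h_n(0,\cdot)=0,\qquad h_n(T,\cdot)=g_n.\tag{9}
$$

**Lemma 2.** Let $\rho\in C^n$ and let $u$ solve (2). Put $a=Pu$, $w=Qu$, $Z=(0,a)$ and $z=w-h_n(t,a)$. Then
$$
\begin{aligned}
\partial_tz+\varepsilon^{-1}Lz+\rho\,Q(v\cdot\nabla z)={}&\varepsilon^{-1}L(h_{n+1}-h_n)+\rho\,Q\big[\mathcal F(Z,w)-\mathcal F(Z,h_n)\big]\\
&-\rho\,Q\,DH_n\big[\mathcal S(Z,w)-\mathcal S(Z,h_n)\big].
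\end{aligned}\tag{10}
$$

*Proof.* First we check that (8) commutes with relabelling of particles. Use $X$ in place of $Y$ as the variable, and fix a real diffeomorphism $X'$. By definition,
$$
\mathsf M_{X\circ X'}(U\circ X')=(\mathsf M_XU)\circ X' .
$$
The map $(X,A)\mapsto(X\circ X',A\circ X')$ is bounded and affine, so identities of this kind can be differentiated in $(X,A)$. It follows that $\mathcal S$ and $\mathcal F$ commute with composition by $X'$. By induction so does each $H_j$, for real arguments such that $X$ and $X\circ X'$ lie in the domain. In particular,
$$
H_n\big(t,Y,a\circ(\mathrm{id}+Y)\big)=h_n(t,a)\circ(\mathrm{id}+Y).\tag{11}
$$

By continuous dependence it suffices to prove (10) when $u$ is smooth in $x$. Fix $t_0$, and let $X(t)=\mathrm{id}+Y(t)$ be the flow of $\rho v$ with $Y(t_0)=0$. Put
$$
U=u\circ X,\qquad A=a\circ X=P_YU,\qquad W=w\circ X=Q_YU .
$$
At $t_0$ we have $\dot Y=\rho v$ and $\dot U=D_tu$. By (2), $PD_tu=0$ and $QD_tu=-\varepsilon^{-1}Lw$. Hence, at $t_0$,
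$$
(\dot Y,\dot A)=\rho\,\mathcal S(Z,w),\qquad \dot W=-\varepsilon^{-1}Lw+\rho\,\mathcal F(Z,w).
$$
By (11), $z\circ X=W-H_n(t,Y,A)$ near $t_0$. Differentiating at $t_0$ gives
$$
D_tz=-\varepsilon^{-1}Lw+\rho\,\mathcal F(Z,w)-\partial_tH_n-\rho\,DH_n\,\mathcal S(Z,w).
$$
Apply $Q$, and eliminate $Q\partial_tH_n$ by means of
$$
\varepsilon^{-1}Lh_{n+1}=Q\big[\rho\,\mathcal F(Z,h_n)-\partial_tH_n-\rho\,DH_n\,\mathcal S(Z,h_n)\big],
$$
which follows from (8). This gives (10). ∎

For $n,\Lambda\ge1$, say that $\rho:\mathbb R\to[0,1]$ has *type* $(n,\Lambda)$ if $\rho\in C^n$ and $|\rho^{(j)}|\le j!\,\Lambda^j$ for $1\le j\le n$.

**Lemma 3.** For each $M$ there are $c_0,C>0$ with the following property. If $\rho$ has type $(n,\Lambda)$ and $\varepsilon\Lambda n\le c_0$, then for real $t$, $Y=0$, complex $\|A\|_s\le M$, and $0\le j\le n$,
$$
\|H_j\|_s+\|DH_j\|\le C\varepsilon,\qquad \|H_{j+1}-H_j\|_s\le C\varepsilon2^{-j}.
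$$

*Proof.* Fix $t_0$. At $t_0$, the maps $H_0,\dots,H_{n+1}$ depend on $\rho$ only through $\rho(t_0),\dots,\rho^{(n)}(t_0)$. So we may replace $\rho$ by its Taylor polynomial of degree $n$. Then $|\rho|\le2$ on the complex disc $|t-t_0|<1/(2\Lambda)$.

For $0\le j\le n$, put $\vartheta_j=1-j/(2n)$ and
$$
\mathcal D_j=\Big\{|t-t_0|<\frac{\vartheta_j}{2\Lambda},\ \ \|Y\|_s<\vartheta_jr_0,\ \ \|A\|_s<M+\vartheta_j\Big\}.
$$
Let $d_j=\sup_{\mathcal D_j}\|H_{j+1}-H_j\|_s$. By (8), $d_0\le C_1\varepsilon$.

Let $1\le j\le n$, and suppose $d_i\le C_1\varepsilon2^{-i}$ for $i<j$. Then $H_j$ and $H_{j-1}$ are bounded by $2C_1\varepsilon\le1$ on $\mathcal D_{j-1}$. With $E=H_j-H_{j-1}$, the difference $H_{j+1}-H_j$ equals $\varepsilon K_Y$ applied to
$$
\begin{aligned}
&\rho\big[\mathcal F(Z,H_j)-\mathcal F(Z,H_{j-1})\big]-\partial_tE-\rho\,DE\,\mathcal S(Z,H_j)\\
&\qquad-\rho\,DH_{j-1}\big[\mathcal S(Z,H_j)-\mathcal S(Z,H_{j-1})\big].
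\end{aligned}
$$
On $\mathcal D_j$, Cauchy's estimate gives
$$
\|\partial_tE\|_s\le4\Lambda n\,d_{j-1},\qquad \|DE\|\le\frac{2n}{r_0}d_{j-1},\qquad \|DH_{j-1}\|\le\frac{2n}{r_0}.
$$
So $d_j\le C_2\varepsilon\Lambda n\,d_{j-1}$, with $C_2$ independent of $j,n,\Lambda,\varepsilon$. Taking $c_0\le1/(2C_1+2C_2)$ closes the induction.

Thus $\|H_j\|_s\le2C_1\varepsilon$ on $\mathcal D_n$. Since $\vartheta_n=1/2$, one more Cauchy estimate bounds $DH_j$ at the stated points. ∎

Under the hypotheses of Lemma 3, the right side of (10) is at most $C(2^{-n}+\|z\|_s)$ in $H^s$ as long as $\|u\|_s\le M$. By (5) and Gronwall's inequality,
$$
\|z(t)\|_s\le e^{C|t|}\big(\|z(0)\|_s+C2^{-n}\big).\tag{12}
$$

## 4. Lifespan and proof of Theorem 1

The next lemma uses potential vorticity to control the solution, in the spirit of [2].

**Lemma 4.** Given $R,T>0$, there are $M,\delta,\varepsilon_0,C>0$ with the following property. Let $\rho\equiv1$ or let $\rho$ be a ramp, and let $\varepsilon\le\varepsilon_0$. If $\|Pu(t_0)\|_s\le R$ and $\|Qu(t_0)\|_s\le\delta$, then the solution of (2) exists for $|t-t_0|\le T$, and
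$$
\|u(t)\|_s\le M,\qquad \|Qu(t)\|_s\le C\big(\|Qu(t_0)\|_s+\varepsilon\big).
$$

*Proof.* Consider the largest interval about $t_0$, within $|t-t_0|\le T$, on which $\|u\|_s\le M$ and $\|Qu\|_s\le1$. Here $M>R+1$ will be chosen below. If $\varepsilon$ is small in terms of $M$, then $\varepsilon\|\mathcal N(u)\|_{s-1}\le1$ on this interval.

We first bound $\|u\|_s$, with constants that do not depend on $M$. By (6) and $\int|\dot\rho|\le1$, we have $\|q\|_{L^\infty}\le C(R+1)$. Also $\|u-G\Delta_*^{-1}q\|_s\le C$. The logarithmic inequality of [1] therefore gives
$$
\|u\|_s\le C(1+\|q\|_{s-1}),\qquad \|\nabla v\|_{L^\infty}\le C(1+\|q\|_{L^\infty})\log(e+\|q\|_{s-1}).
$$
Moser's product estimate, applied to the derivatives of (6), gives
$$
\Big|\frac d{dt}\|q\|_{s-1}\Big|\le C\big(\|\nabla v\|_{L^\infty}\|q\|_{s-1}+\|v\|_s\|q\|_{L^\infty}+\dot\rho\big).
$$
So $y=\log(e+\|q\|_{s-1})$ satisfies $|\dot y|\le C_R(y+\dot\rho)$. Hence $\|u\|_s\le M_1(R,T)$, and we fix $M>2M_1$.

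Next we use Lemma 2 with $n=1$. Directly from (8),
$$
\|H_1\|_s+\|DH_1\|\le C_M\varepsilon,\qquad \|h_2-h_1\|_s\le C_M\varepsilon^2(1+\dot\rho).
$$
By (10) and (5), $\|Qu(t)\|_s\le C_{M,T}(\|Qu(t_0)\|_s+\varepsilon)$. This is at most $1/2$ when $\delta$ and $\varepsilon_0$ are small. Both assumed bounds have been improved, so the interval is all of $|t-t_0|\le T$. ∎

**Proof of Theorem 1.** The function $\rho\equiv1$ has type $(n,1)$ for every $n$. Put $h^\varepsilon=g_n$ with $n=\lfloor c_0/\varepsilon\rfloor$. Lemma 3 gives the bounds in (a), inequality (12) gives (b), and Lemma 4 gives (c).

Finally, let $a=Pa$ be steady and suppose $g_j(a)=0$. Apply (10), with $j$ in place of $n$, to $u\equiv a$. It gives $Lg_{j+1}(a)=0$, and so $g_{j+1}(a)=0$. By induction, $h^\varepsilon(a)=0$. ∎

## 5. Proof of Theorem 2

If $u$ solves (1) with parameter $\varepsilon$, then $\gamma^{-1}u(t/\gamma)$ solves it with parameter $\gamma\varepsilon$. This replaces $h$ by $\gamma^{-1}h(\gamma\,\cdot)$, which has the same Lipschitz constant. So we may assume $\gamma=1$, and also $\tau\le1$. The same scaling, with $\gamma\to0$ and $r=s$, deduces the Corollary from Theorem 2.

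Now $\bar v=(-\sin x_1\cos x_2,\ \cos x_1\sin x_2,\ 0)$. Define the matrix $\Sigma(x)$ by $\Sigma u=v\cdot\nabla\bar u$. Then $\Sigma_0:=\Sigma(0)=\operatorname{diag}(-1,1,0,0)$. Put
$$
\nu=N/\varepsilon,\qquad m=e^{-\nu},\qquad t_*=3\nu,\qquad \xi(t)=(e^t,-e^{-t},m).
$$

### 5.1 Wave emission at the stagnation point

**Lemma 5.** Let $U=(V,B)\in\mathbb C^4$ solve
$$
\dot U=-\varepsilon^{-1}L(\xi)U-(2\Pi(\xi)-I)\Sigma_0U\tag{13}
$$
on $[-t_*,t_*]$, with $\xi\cdot V=0$ at $t=-t_*$. Then $\mathfrak q=\xi_1V_2-\xi_2V_1+\beta mB$ is constant. For small $\varepsilon$,
$$
m^2|\mathfrak q|\le|U(t_*)|+2|U(-t_*)| .
$$

*Proof.* From (13), $\xi\cdot\dot V=\xi_2V_2-\xi_1V_1=-\dot\xi\cdot V$. So $\xi\cdot V=0$ for all $t$. Put $\varpi=\xi_1V_2-\xi_2V_1$ and $\Xi=\xi_1^2+\xi_2^2=2\cosh2t$. Then (13) reads
$$
\begin{aligned}
\dot V_1&=\varepsilon^{-1}fV_2+V_1+\mathfrak p\,\xi_1,&\qquad \dot V_3&=\nu B+\mathfrak p\,m,\\
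\dot V_2&=-\varepsilon^{-1}fV_1-V_2+\mathfrak p\,\xi_2,& \dot B&=-\nu V_3,
\end{aligned}
$$
where
$$
(\Xi+m^2)\,\mathfrak p=-\varepsilon^{-1}(f\varpi+NmB)+2(\xi_2V_2-\xi_1V_1).
$$
It follows that $\dot\varpi=\varepsilon^{-1}fmV_3=-\beta m\dot B$, so $\mathfrak q$ is constant.

The constraint gives $\Xi\,(V_1,V_2)=\varpi(-\xi_2,\xi_1)-mV_3(\xi_1,\xi_2)$. Since $\xi_1\xi_2=-1$, we get
$$
\xi_2V_2-\xi_1V_1=-2\varpi/\Xi+O(m|V_3|).
$$
Substituting $\varpi=\mathfrak q-\beta mB$, we find that $y=(V_3,B)$ satisfies
$$
\dot y=\nu\begin{pmatrix}0&1\\-1&0\end{pmatrix}y-m\,\mathfrak q\,F(t)\binom10+\mathfrak e(t),
$$
where
$$
F=\frac f{\varepsilon\Xi}+\frac4{\Xi^2}=\frac f{2\varepsilon}\operatorname{sech}2t+\operatorname{sech}^22t,\qquad
|\mathfrak e|\le\frac{Cm^2}{\varepsilon\,\Xi}\big(|y|+m|\mathfrak q|\big).
$$
The homogeneous flow is a rotation, $\Xi^{-1}$ is integrable, and $m^2/\varepsilon\to0$. Hence $\sup|y|\le2|y(-t_*)|+Cm|\mathfrak q|/\varepsilon$, and therefore
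$$
\int_{-t_*}^{t_*}|\mathfrak e|\,dt\le|y(-t_*)|+Cm^3\varepsilon^{-2}|\mathfrak q| .
$$
Since $F$ is real, Duhamel's formula now gives
$$
m|\mathfrak q|\,\Big|\int_{-t_*}^{t_*}Fe^{i\nu t}dt\Big|\le|y(t_*)|+2|y(-t_*)|+Cm^3\varepsilon^{-2}|\mathfrak q| .
$$
The classical Fourier transforms of $\operatorname{sech}$ and $\operatorname{sech}^2$ give, for small $\varepsilon$,
$$
\int_{\mathbb R}Fe^{i\nu t}dt=\frac{\pi f}{4\varepsilon\cosh(\pi\nu/4)}+\frac{\pi\nu}{4\sinh(\pi\nu/4)}\ge e^{-\pi\nu/4}.
$$
The tails $|t|>t_*$ contribute $O(\varepsilon^{-1}e^{-6\nu})$. As $\pi/4<1$, the truncated integral exceeds $2m$. Since $Cm\varepsilon^{-2}\le1$ for small $\varepsilon$, the lemma follows. ∎

### 5.2 The nonlinear argument

Let $h$ satisfy (4). Assume, for a number $\eta>0$ chosen below:

**(H)** Every solution starting on the graph of $h$ satisfies $\|Qu-h(Pu)\|_r\le\eta^2$ for $0\le t\le\tau$, as long as it exists and $Pu$ stays in $\mathcal B$.

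We derive a contradiction for small $\varepsilon$. Constants $C$ depend only on the fixed data of the theorem. The symbol $\mathsf E$ denotes a quantity of the form $e^{C/\varepsilon}$, which may change from line to line.

We use three parameters $\mu\in\mathbb N$, $\lambda\in m^{-1}\mathbb N$ and $\eta$, on which no $C$ or $\mathsf E$ depends. The proof imposes finitely many conditions of the forms
$$
\mu\ge\mathsf E,\qquad \lambda\ge\mathsf E\mu^6,\qquad \eta\le(\mathsf E\lambda^{2s+1})^{-1}.\tag{14}
$$
They can be met in this order with $\eta\ge e^{-C'/\varepsilon}$. So a contradiction proves the theorem.

**Step 1: potential vorticity as a coordinate.** Let $u_1,u_2$ lie within $H^s$-distance 1 of $\bar u$, with $Pu_i\in\mathcal B$, and put $z_i=Qu_i-h(Pu_i)$. By (7),
$$
\|P(u_1-u_2)\|_r\le C\|q(u_1)-q(u_2)\|_{r-1}+C\varepsilon\|u_1-u_2\|_r .
$$
Combining this with (4) gives, for small $\varepsilon$,
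$$
\|u_1-u_2\|_r\le C\big(\|q(u_1)-q(u_2)\|_{r-1}+\|z_1\|_r+\|z_2\|_r\big).\tag{15}
$$

Put $\bar q=q(\bar u)$, and note that $\mathcal N(\bar u)=0$. Let $\theta$ have mean zero and $H^{s-1}$ norm below a small fixed constant. By (4) and (7), the map
$$
a\mapsto\bar u+G\Delta_*^{-1}\big(\theta-\varepsilon\mathcal N(a+h(a))\big)
$$
preserves a ball $\|a-\bar u\|_s\le C\|\theta\|_{s-1}$ and contracts it in $H^r$. This ball is complete in the $H^r$ metric. The fixed point gives a point $\Gamma(\theta)=a+h(a)$ of the graph with
$$
q(\Gamma(\theta))=\bar q+\theta,\qquad \|\Gamma(\theta)-\bar u\|_s\le C\|\theta\|_{s-1}.
$$
By (15), $\Gamma$ is Lipschitz from $H^{r-1}$ to $H^r$.

**Step 2: wave packets.** Let $d=(2\mu+1)^3$, so that $d\le\lambda^{1/2}\le\lambda m/2$ by (14). Let $\varphi(x_3)$ be a complex trigonometric polynomial of degree at most $d$ and unit $L^2$ norm. For $|t|\le t_*$, put
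$$
\Psi(t,x)=\lambda^{1/2}\chi(\lambda^{1/2}e^tx_1,\ \lambda^{1/2}e^{-t}x_2)\,\varphi(x_3)\,e^{i\lambda\xi(t)\cdot x}.
$$
Here $\chi\in C_c^\infty(\mathbb R^2)$ is fixed and normalised so that $\|\Psi\|_0=1$. The support of $\Psi$ lies in $|x_1|+|x_2|\le\mathsf E\lambda^{-1/2}$, so $\Psi$ is a function on $\mathbb T^3$. All its vertical frequencies are at least $\lambda m/2$.

Direct differentiation gives
$$
\|(\nabla-i\lambda\xi)^j\Psi\|_0\le\mathsf E\lambda^{j/2}\qquad(1\le j\le2s+2).\tag{16}
$$
Consequently, for integers $|j|\le s$,
$$
\|\Psi(t)\|_j\le C\,(\lambda|\xi(t)|)^j.\tag{17}
$$
For negative $j$, this uses that the modes $|k|\le\lambda|\xi|/2$ have total $L^2$ norm at most $\mathsf E\lambda^{-s-1}$, by (16).

The operator $\partial_t-x_1\partial_1+x_2\partial_2$ annihilates $\Psi$. The difference $\bar v-(-x_1,x_2,0)$ vanishes to third order on the $x_3$-axis. Therefore
$$
\|(\partial_t+\bar v\cdot\nabla)\Psi\|_j\le\mathsf E\lambda^{j-1/2}\qquad(0\le j\le s).\tag{18}
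$$
Any entry $\mathsf m$ of the symbols $\Pi$ or $L$ satisfies $|\mathsf m(k)-\mathsf m(\xi)|\le C|k-\lambda\xi|/\lambda$. By (16) and the size of the support,
$$
\|(\mathsf m(-i\nabla)-\mathsf m(\xi))\Psi\|_0+\|(\Sigma-\Sigma_0)\Psi\|_0\le\mathsf E\lambda^{-1/2}.\tag{19}
$$
The functions estimated in (16), (18) and (19) also have vertical frequencies at least $\lambda m/2$. So their $H^{-r}$ norms are at most $\mathsf E\lambda^{-r}$ times their $L^2$ norms.

**Step 3: choice of the packet.** We know nothing about the frequency content of $h$, so we remove its low modes by a topological argument. Send $\varphi$ to the part of
$$
\Gamma\big(\eta\operatorname{Re}\Psi(-t_*)\big)-\Gamma\big(-\eta\operatorname{Re}\Psi(-t_*)\big)
$$
with frequencies $|k|\le\mu$. This is a continuous odd map from the sphere $S^{4d+1}$ to a real vector space of dimension at most $4d$. By the Borsuk–Ulam theorem it has a zero. Fix such a $\varphi$.

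**Step 4: two pseudo-orbits.** Divide $[-t_*,t_*]$ into $O(1/\varepsilon)$ intervals of length at most $\tau$. Start from $u_\pm(-t_*)=\Gamma(\pm\eta\operatorname{Re}\Psi(-t_*))$ and follow (1) on each interval. At the end of each interval, return to the graph by replacing $u_\pm$ with $\Gamma(q(u_\pm)-\bar q)$.

Put $\tilde u_\pm=u_\pm-\bar u$. While $\|\tilde u_\pm\|_s$ is small, each interval multiplies it by at most $C$, by (5). So does each return, by Step 1. Thus
$$
\|\tilde u_\pm\|_s\le\mathsf E\eta\lambda^{s-1}.
$$
This is small by (14), so the construction is valid throughout. By (H) and (15), each jump has $H^r$ norm at most $C\eta^2$.

The functions $\theta_\pm=q(u_\pm)-\bar q$ have no jumps. They have smooth initial data and solve
$$
\partial_t\theta_\pm+v_\pm\cdot\nabla\theta_\pm=-\tilde v_\pm\cdot\nabla\bar q .
$$
By (5), $\|\theta_\pm\|_s\le\mathsf E\eta\lambda^s$.

Put $u'=u_+-u_-$ and $\theta'=\theta_+-\theta_-$. Between jumps,
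$$
\partial_tu'+\varepsilon^{-1}Lu'+\Pi(\bar v\cdot\nabla u'+\Sigma u')=\mathcal R_1,\tag{20}
$$
$$
(\partial_t+\bar v\cdot\nabla)\theta'=-v'\cdot\nabla\bar q+\mathcal R_2.\tag{21}
$$
The remainders consist of the quadratic terms $\Pi(\tilde v_\pm\cdot\nabla\tilde u_\pm)$ and $\tilde v_\pm\cdot\nabla\theta_\pm$. Hence $\|\mathcal R_i\|_{s-1}\le\mathsf E\eta^2\lambda^{2s}$.

**Step 5: the Lipschitz bound forbids amplification.** Put $k_*=\lambda|\xi(t_*)|=\lambda|\xi(-t_*)|$ and $\alpha=\eta k_*^{r-1}$. By (15) and (17), $\|u'(-t_*)\|_r\le C\alpha$. By Step 3, $\|u'(-t_*)\|_{r-1}\le C\alpha/\mu$.

Applying (5) to (20), and adding the jumps, gives
$$
\|u'(t)\|_{r-1}\le\mathsf E\big(\alpha/\mu+\eta^2\lambda^{2s}\big).
$$
The function $\theta'-2\eta\operatorname{Re}\Psi$ vanishes at $-t_*$. So (21), (18) and (14) give
$$
\|\theta'-2\eta\operatorname{Re}\Psi\|_{r-1}\le\mathsf E\big(\alpha/\mu+\eta^2\lambda^{2s}+\eta\lambda^{r-3/2}\big)\le\alpha .
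$$
By (15), (17) and (H), we conclude that
$$
\|u'(t)\|_r\le\mathsf E\alpha\quad(|t|\le t_*),\qquad \|u'(\pm t_*)\|_r\le C\alpha.\tag{22}
$$

**Step 6: the dynamics forces amplification.** Let $\hat u(t)=\int u'\,\overline\Psi\,dx\in\mathbb C^4$. By (17) and (22),
$$
|\hat u(\pm t_*)|\le C\alpha k_*^{-r}=C\eta/k_*.\tag{23}
$$
Since $\operatorname{div}(\bar v\cdot\nabla v')=\operatorname{div}(v'\cdot\nabla\bar v)$, equation (20) can be written as
$$
(\partial_t+\bar v\cdot\nabla)u'=-\varepsilon^{-1}Lu'-(2\Pi-I)\Sigma u'+\mathcal R_1 .
$$
Pair this with $\overline\Psi$ and move the operators onto $\Psi$. Then use (22) and the $H^{-r}$ forms of (18) and (19). We find that $\hat u$ solves (13) up to an error of size at most
$$
\mathsf E\big(\eta\lambda^{-3/2}+\eta^2\lambda^{2s}\big).
$$
The same quantity bounds the sum of the jumps of $\hat u$. It also bounds $(I-\Pi(\xi))\hat u$, because $\Pi u'=u'$.

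Let $U$ solve (13) exactly, with $U=\Pi(\xi)\hat u$ at $t=-t_*$. Since $L(\xi)$ is skew, the propagator of (13) is bounded by $\mathsf E$. So $|U-\hat u|\le\eta/k_*$ on $[-t_*,t_*]$, by (14). Lemma 5 and (23) now give
$$
m^2|\mathfrak q|\le C\eta/k_*\le C\eta\,\lambda^{-1}e^{-t_*}.\tag{24}
$$

It remains to compute $\mathfrak q$ at $t=-t_*$, where $U$ and $\hat u$ give it the same value. At that time $\theta'=\eta(\Psi+\overline\Psi)$. Also $\int\Psi^2=0$, because the vertical frequencies of $\Psi$ are positive. Hence
$$
\eta=\int\theta'\,\overline\Psi=\int(\ell u')\,\overline\Psi+\varepsilon\int\big(\mathcal N(u_+)-\mathcal N(u_-)\big)\overline\Psi .
$$
By (16) and (22), the first term on the right is $i\lambda\mathfrak q+O(\mathsf E\eta\lambda^{-1/2})$. By (7), (17) and (22), the second is at most $C\varepsilon\alpha k_*^{1-r}=C\varepsilon\eta$ in modulus.

Therefore $|\mathfrak q|\ge\eta/(2\lambda)$, and (24) yields $e^{N/\varepsilon}=m^2e^{t_*}\le C$. This is false for small $\varepsilon$. ∎

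## 6. Proof of Theorem 3

In this section $s\ge4$. The main point is that a change in the waves changes the geostrophic part by only $O(\varepsilon)$ times as much.

**Lemma 6.** Let $u_1,u_2$ solve (2) on $[0,T]$ for some ramp, with $\|u_i\|_s\le M$. Put $u'=u_1-u_2$ and $S=\sup_t\|u'(t)\|_1$. Then for every $t_0\in[0,T]$ and $\varepsilon\le1$,
$$
S\le C\|u'(t_0)\|_1,\qquad \sup_t\|Pu'(t)\|_1\le C\big(\|Pu'(t_0)\|_1+\varepsilon S\big),
$$
where $C=C(M,T)$ does not depend on the ramp.

*Proof.* The difference solves
$$
\partial_tu'+\varepsilon^{-1}Lu'+\rho\,\Pi(v_1\cdot\nabla u'+v'\cdot\nabla u_2)=0,\tag{25}
$$
where $v_1$ now denotes the velocity of $u_1$. The first bound follows from (5).

Let $D=\partial_t+\rho v_1\cdot\nabla$ and $q_i=q(u_i)$. Below, $O(\cdot)$ refers to the $L^2$ norm. By (6) and (7),
$$
D(q_1-q_2)=-\rho\,v'\cdot\nabla q_2+O(\varepsilon\dot\rho S).
$$
Write $(\cdot)_v$ for the velocity part, and put $y=(Ku')_v$. Then $\|y\|_1\le CS$. Applying $K$ to (25) gives
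$$
Dy=-\varepsilon^{-1}(Qu')_v+O(S).
$$
Since $s\ge4$, we have $\|\nabla q_2\|_{L^\infty}\le C$. By (6), also $\|D\nabla q_2\|_1\le C(1+\dot\rho)$. A product of two $H^1$ functions lies in $L^2$. Hence $\tilde q=q_1-q_2-\varepsilon\rho\,y\cdot\nabla q_2$ satisfies
$$
D\tilde q=-\rho\,(Pu')_v\cdot\nabla q_2+O\big(\varepsilon(1+\dot\rho)S\big),\qquad \tilde q=\ell u'+O(\varepsilon S).
$$
Thus $\big|\frac d{dt}\|\tilde q\|_0\big|\le C\|\tilde q\|_0+C\varepsilon(1+\dot\rho)S$. Gronwall's inequality and $\int\dot\rho=1$ give the second bound. ∎

**Parts (a) and (b).** Take $\delta\le1/2$ from Lemma 4, and let
$$
\mathcal W=\{w\in Q\mathcal H^s:\|w\|_s\le\delta\}.
$$
This set is complete in the $H^1$ metric. For $w\in\mathcal W$, Lemma 4 bounds the backward solution in $H^s$. A second application, with that bound in place of $R$, bounds the forward solution and gives $\|\Phi_a(w)\|_s\le C\varepsilon$. So $\Phi_a$ maps $\mathcal W$ into itself for small $\varepsilon$.

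The backward solutions for $w$ and $w'$ have the same geostrophic part at time $T$. By Lemma 6, their geostrophic parts at time $0$ differ by at most $C\varepsilon\|w-w'\|_1$ in $H^1$. Applying Lemma 6 to the forward solutions then gives
$$
\|\Phi_a(w)-\Phi_a(w')\|_1\le C\varepsilon\|w-w'\|_1 .
$$
So $\Phi_a$ has a unique fixed point in $\mathcal W$, and the iterates converge to it at the stated rate.

Every solution of (2)–(3) with $Qu(T)\in\mathcal W$ gives a fixed point. Conversely, at the fixed point let $u'$ be the forward solution minus the backward one. Then $Pu'(0)=0$ and $Qu'(T)=0$. Lemma 6 gives
$$
S\le C\|u'(T)\|_1=C\|Pu'(T)\|_1\le C\varepsilon S ,
$$
so $u'=0$. The two solutions therefore coincide and satisfy (3).

Finally, let $u'$ be the difference of the solutions of (2)–(3) for $a$ and $a'$. Since $Qu'(0)=0$, Lemma 6 gives $S\le C\|Pu'(0)\|_1\le C(\|a-a'\|_1+\varepsilon S)$. Hence
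$$
\sup_t\|u'(t)\|_1\le C\|a-a'\|_1.\tag{26}
$$

**The upper bounds in (c) and (d).** The solution of (2)–(3) is bounded in $H^s$ uniformly in $\varepsilon$ and the ramp. Suppose the ramp has type $(n,\Lambda)$, with $\varepsilon\Lambda n\le c_1$ for a small constant $c_1$. By (9), $z(0)=0$ and $z(T)=\mathcal O(a)-g_n(a)$. So (12) gives $\|\mathcal O(a)-g_n(a)\|_s\le C2^{-n}$. Lemma 3 gives the same bound for $g_n(a)-h^\varepsilon(a)$. Therefore
$$
\mathcal E(\varepsilon)\le C2^{-n}.\tag{27}
$$

A ramp of Gevrey class $\sigma$ has type $(n,Cn^{\sigma-1})$ for every $n$. Taking $n=\lfloor c\,\varepsilon^{-1/\sigma}\rfloor$ in (27) proves the "if" part of (c).

For (d) we use the classical construction in [6, §1.3]. Let $\Theta=\sum_{i=1}^{n+1}1/i$ and $\tau_i=T/(i\Theta)$. Let $\rho$ be the convolution of the Heaviside function with the $n+1$ densities $\tau_i^{-1}\mathbf 1_{[0,\tau_i]}$. This is a $C^n$ ramp. Differentiating each of the first $j$ densities once gives
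$$
|\rho^{(j)}|\le\prod_{i\le j}\frac2{\tau_i}=j!\,\Big(\frac{2\Theta}T\Big)^j .
$$
So $\rho$ has type $(n,C\log(n+2))$. We may therefore take $n=\lfloor c/(\varepsilon\log(1/\varepsilon))\rfloor$ in (27).

**The converse in (c).** Let $a_0=(v_0,b_0)$ be the positive multiple of $G(\cos x_1+\cos(x_2+x_3))$ with $\|a_0\|_s=R$. Put $\zeta=Q(v_0\cdot\nabla a_0)$.

At $k=(1,1,1)$, the Fourier coefficient of $v_0\cdot\nabla a_0$ is a nonzero multiple of $(-1,-1,0,\beta)$. This vector is not in $\ker Q(k)$, which is spanned by $(1,1,1,0)$ and $(-1,1,0,\beta)$. So $\hat\zeta(k)\neq0$.

Let $u$ solve (2)–(3) with $a=\eta a_0$, where $0\le\eta\le1/2$. By (26) with $a'=0$, we have $\|u\|_1\le C\eta$. Hence
$$
\|v\cdot\nabla u\|_{-1}\le C\|v\otimes u\|_0\le C\eta^2 .
$$
Integrating the equation for $Pu$ from $T$, and the equation for $Qu$ from $0$, gives $\|u-\eta a_0\|_{-1}\le C\eta^2$. By the duality of $H^{-1}$ and $H^1$, the $k$-th Fourier coefficient of $Q(v\cdot\nabla u)-\eta^2\zeta$ is $O(\eta^3)$, uniformly in $\varepsilon$.

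Duhamel's formula and one integration by parts now give, on the mode $k$,
$$
\mathcal O(\eta a_0)=-\varepsilon\eta^2K\zeta+\varepsilon\eta^2K\int_0^T\dot\rho(t)\,e^{-(T-t)L/\varepsilon}\zeta\,dt+O(\eta^3).
$$

On the other hand, induction in (8) shows that every $H_j$ vanishes to second order at $A=0$. For $\rho\equiv1$ and $j\ge1$, its quadratic part is $\varepsilon K_Y\mathcal F(Z,0)$. Differentiating the definition of $Q_Y$ gives $DQ_0[v]=[v\cdot\nabla,Q]$, so $\mathcal F((0,a_0),0)=-\zeta$. By Lemma 3, $h^\varepsilon(\eta a_0)$ is uniformly bounded for complex $|\eta|\le1$. Cauchy's estimate therefore gives
$$
h^\varepsilon(\eta a_0)=-\varepsilon\eta^2K\zeta+O(\eta^3).
$$

Put $I=\big|\int\dot\rho(t)\,e^{i\Omega(k)t/\varepsilon}dt\big|\le1$. On the range of $Q(k)$, the matrix $L(k)$ is normal with eigenvalues $\pm i\Omega(k)$, and $\dot\rho$ is real. Subtracting the two expansions therefore yields
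$$
\mathcal E(\varepsilon)\ge c\,\varepsilon\eta^2I-C\eta^3 .
$$
Choosing $\eta$ to be a small multiple of $\varepsilon I$ gives $\mathcal E(\varepsilon)\ge c\,(\varepsilon I)^3$.

Now suppose $\mathcal E(\varepsilon)=O(\exp(-c\varepsilon^{-1/\sigma}))$. Then the Fourier transform of $\dot\rho$ at frequency $\nu$ is $O(\exp(-c'|\nu|^{1/\sigma}))$. Fourier inversion gives $|\rho^{(j)}|\le C^j\,j!^{\,\sigma}$, so the ramp is of Gevrey class $\sigma$. ∎
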